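\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,tikz-cd,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mfd}{\mathbf{Mfd}}
\newcommand{\Cart}{\mathbf{Cart}}
\newcommand{\Cob}{\mathbf{Cob}}
\newcommand{\Cobf}{\mathbf{Cobf}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\hq}{/\!\!/}
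\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\inte}{int}

\title{The homotopy type of the squares $K$-theory of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we determine the squares $K$-theory spectrum of compact $n$-manifolds. It is the fiber of a Pontryagin--Thom map from a suspension spectrum, which records boundaries, to a Thom spectrum over Haefliger's classifying space for foliations. The same holds for manifolds with any local geometric structure, such as a complex structure or a hyperbolic metric. For the topologized theory the Thom spectrum is the Madsen--Tillmann spectrum, and we answer a question of Merling, Raptis and Semikina by identifying this theory with a cobordism category. As an application we show that all higher $K$-groups of the oriented topologized theory are detected by the boundary, the Euler characteristic and the signature: integrally in odd dimensions, and up to finite groups in even dimensions.
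\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The study of cut-and-paste invariants of manifolds began with J\"anich \cite{janich} and with Karras, Kreck, Neumann and Ossa \cite{KKNO}. The group $SK_n$ is generated by the closed oriented $n$-manifolds, with addition given by disjoint union, subject to the relation
\[[M\cup_\phi M']=[M\cup_\psi M']\qquad\text{for any two gluing maps }\phi,\psi.\]
The basic theorem of the subject is that the Euler characteristic and the signature together detect every element of $SK_n$.

This group is one of the examples that led Campbell, Kuijper, Merling and Zakharevich to define squares $K$-theory \cite{CKMZ}. Applied to compact $n$-manifolds and the four-term relation
\[[M\cup M']+[M\cap M']=[M]+[M'],\]
their construction produces a spectrum. Hoekzema, Merling, Murray, Rovi and Semikina \cite{HMMRS} showed that in the oriented case its $\pi_0$ is the analogue of $SK_n$ for manifolds with boundary. Merling, Raptis and Semikina \cite{MRS} defined a topologized version $K^\square_\Delta$, in which diffeomorphism groups carry their usual topology, and found classes in $K_1$ which are detected by the Kervaire semicharacteristic. They also mapped a category $\Cobf$ of cobordisms with free boundary to $K$-theory, proved that
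\[\Omega B\Cobf\longrightarrow K^\square_\Delta\]
is an isomorphism on $\pi_0$, and asked whether it is an equivalence. For polytopes, Malkiewich has identified the entire scissors congruence spectrum as a Thom spectrum \cite{malkiewich}. No such description was available for manifolds, and to our knowledge no higher $K$-group had been computed in any positive dimension.

To see what the answer should be, consider a simplex in the $K$-theory construction, that is, a filtered manifold $M_0\subset\dots\subset M_p$. Distinguished squares allow us to alter $M_0$ away from the rest of the manifold, so only the successive differences matter. These form a string of composable cobordisms. The only part of such a string that $K$-theory does not see is a closed $(n-1)$-manifold which passes unchanged from beginning to end. Thus $K$-theory should be a cobordism category with its objects collapsed. However, this cobordism category is discrete: an isotopy is not a path in it, and a cylinder is not invertible. The theorem of Galatius, Madsen, Tillmann and Weiss \cite{GMTW} therefore does not apply to it directly.

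The goal of this paper is to make this picture precise and to compute the discrete cobordism category. We do so for manifolds equipped with a section of an \emph{arbitrary} sheaf $F$, with no flexibility assumption. Our main result (Theorem~\ref{thm:main}) is a fiber sequence of spectra
\[K^\square(\Mfd^F)\xrightarrow{\ \partial\ }\bigvee_N\Sigma^\infty_+B\Aut(N)\longrightarrow\tau_{\geq0}\Sigma\,(B\Gamma_F)^{-\nu}.\]
Here $N$ runs over germs of connected boundaries, and $B\Gamma_F$ is Haefliger's classifying space for foliations with transverse structure $F$, with normal bundle $\nu$. The spectra of \cite{CKMZ} and \cite{HMMRS} are the cases in which $F$ is trivial and in which $F$ is the sheaf of orientations. In the topologized theory a Madsen--Tillmann spectrum takes the place of $(B\Gamma_F)^{-\nu}$ (Theorem~\ref{thm:top}), and the question of \cite{MRS} has a positive answer (Theorem~\ref{thm:cobf}).

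These descriptions make the higher $K$-groups accessible. In the oriented topologized theory the classical theorem holds in every degree. For $n$ odd a class is determined by its boundary and its parametrized Euler characteristic; for $n$ even these and one signature determine it up to finite ambiguity (Theorem~\ref{thm:invariants}). For $n\geq2$ the discrete theory has the same $K_1$, and for oriented $3$-manifolds
\[K_1\cong\Z/12\oplus\Z/10\oplus\bigoplus_{\mathbb N}\Z/2.\]
In degree $n+1$ the discrete theory has a further invariant, the Godbillon--Vey number. For hyperbolic $3$-manifolds the kernel of $\partial$ on $K_0$ is rationally the Bloch group of $\CC$, which also governs scissors congruence of hyperbolic polyhedra. (See Section~\ref{sec:compute}.)

There is related earlier work on cobordism categories. Ayala \cite{ayala} studied geometric structures which carry a topology. Nariman \cite{nariman} related flat manifold bundles to the Thom spectrum of $-\nu$ by means of the Mather--Thurston theorem, which is not available for a general $F$. The connection between discrete categories of embeddings and Haefliger's spaces goes back to Segal \cite{segal78} and McDuff \cite{mcduff}. Our main inputs are \cite{GMTW} and the Gromov--Phillips theorem. The computations also use results of Ebert \cite{ebert} and of Galatius and Randal-Williams \cite{GRW17}.

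\section{Squares categories of manifolds}

In this section we define the squares categories that we study. We allow manifolds to carry extra structure and to vary in families; the proofs need both, even for plain manifolds.

Throughout, $n\geq1$ and manifolds are smooth. We write $B\cA$ for the classifying space of a category, and $B\cA_\bullet$ for the realization of a simplicial or semisimplicial category. An equivalence of spaces means a weak equivalence, and diagrams of spaces and spectra are homotopy coherent.

\begin{definition}
Let $\Cart$ be the category of manifolds diffeomorphic to some $\R^k$, and smooth maps. A \emph{family} over $X\in\Cart$ is a smooth fiber bundle $M\to X$ whose fibers are compact $n$-manifolds, possibly with boundary. An \emph{$SK$-embedding} $M\to M'$ is a smooth embedding over $X$ which takes each component of $\partial M$ either onto a component of $\partial M'$ or into the interior of $M'$.

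A \emph{structure} $S$ assigns a set $S(M)$ to each family, contravariantly for $SK$-embeddings and for base change, and takes finite disjoint unions to products. The objects of the squares category $\Mfd^S(X)$ are the families $M$ over $X$ together with an element of $S(M)$. Its horizontal and its vertical morphisms are the structure-preserving $SK$-embeddings, and its basepoint is $\emptyset$. A commutative square
\[\begin{tikzcd} M\ar[r]\ar[d]&M'\ar[d]\\ M''\ar[r]&W\end{tikzcd}\]
is distinguished if it is a pushout, that is, if $M'\cap M''=M$ and $M'\cup M''=W$ inside $W$.
\end{definition}

We use the usual set-theoretic conventions to make these categories small and base change strictly functorial; see \cite[Section 2.1]{MW}.

\begin{example}\label{ex:local}
A \emph{local structure} is a sheaf of sets $F$ on the category of $n$-manifolds without boundary and open embeddings. Orientations, complex structures, symplectic forms and hyperbolic metrics are examples. An $F$-structure on a compact manifold $M$ is an element of $F(\inte M)$ which extends to some $n$-manifold without boundary containing $M$. This defines a structure on families over a point, and we write $\Mfd^F$ for the resulting squares category. The terminal sheaf gives the category of manifolds in \cite{CKMZ}, and the sheaf of orientations gives the category $\Mfd^{\mathrm{or}}$ of \cite{HMMRS}.
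\end{example}

\begin{example}
A \emph{tangential structure} is an $n$-plane bundle $\theta$ over a CW complex $B_\theta$. It defines a structure whose value on $M$ is the set of bundle maps from the vertical tangent bundle of $M$ to $\theta$. Bundle maps are always continuous and fiberwise linear isomorphisms.
\end{example}

We now recall the $K$-theory construction of \cite{CKMZ} in this setting. An object of the category $T_p$ is a chain of $SK$-embeddings $M_0\subset\dots\subset M_p$ in $\Mfd^S(X)$. A morphism $M'_\bullet\to M_\bullet$ is a ladder of distinguished squares. Equivalently, it is a morphism $e\colon M'_p\to M_p$ which restricts to $SK$-embeddings $M_i'\to M_i$ and satisfies
\[e(M'_p\sm M'_i)=M_p\sm M_i\qquad\text{for all }i.\]
These categories form a simplicial category, and $K^\square(\Mfd^S(X))=\Omega BT_\bullet$.

\begin{remark}\label{rem:gamma}
Every category $\cA$ of manifolds below gives a special $\Gamma$-space in the sense of \cite{segal74}. Its value on a finite pointed set $I_+$ is obtained by labelling the components of the manifolds by elements of $I$. A pointed map acts by relabelling, and by deleting the components sent to the basepoint. We write $\Sp(\cA)$ for the associated connective spectrum. This construction commutes with finite products and with realization. All of our comparison maps respect labels, so they induce maps of spectra. This $\Gamma$-space is Segal's construction for disjoint union, so by \cite{maythomason} the spectrum $K^\square$ of \cite{CKMZ} is $\Sigma^{-1}\Sp(T_\bullet)$.
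\end{remark}

\begin{definition}
Let $\Delta^q_e=\{t\in\R^{q+1}\mid\sum t_i=1\}$. For a presheaf $Y$ of spaces or spectra on $\Cart$, let $\Pi Y$ be the realization of $[q]\mapsto Y(\Delta^q_e)$. The \emph{topologized $K$-theory} of a structure $S$ is
\[K^\square_\Delta(S)=\Pi K^\square(\Mfd^S(-)).\]
\end{definition}

For tangential structures this is equivalent to the spectrum of \cite{MRS}; see Remark~\ref{rem:MRS}.

\section{The boundary sequence}\label{sec:boundary}

In this section we express $K$-theory in terms of a category of cobordisms. We fix $X$ and $S$, and ``manifold'' means an object of $\Mfd^S(X)$. Collars are taken fiberwise. Base change plays no role in the proofs, so they apply to Example~\ref{ex:local} as well.

\begin{definition}
A \emph{cobordism} is a manifold $L$ with a partition $\partial L=\partial_-L\sqcup\partial_+L$ of its boundary components. A \emph{cut} of $L$ is a subset $A\supset\partial_-L$ which is the image of an $SK$-embedding. Its \emph{wall} is
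\[w(A)=\partial A\sm\partial_-L.\]
We write $A\leq A'$ if $A\subset A'$ and the inclusion is an $SK$-embedding. We write $A<A'$ if, in addition, the two walls are disjoint. Both relations are transitive. Note that $A<A$ when $w(A)$ is empty.

The category $\cL=\cL^S(X)$ has the cobordisms as its objects. A morphism $(C,e)\colon L'\to L$ consists of a cut $C$ of $L$ and a structure-preserving $SK$-embedding $e\colon L'\to C$ with $e(\partial_+L')=w(C)$. It takes a cut $A$ of $L'$ to the cut
\[e_*A=C\sm e(L'\sm A)\]
of $L$, whose wall is $e(w(A))$. Composition is given by $(C,e)(C',e')=(e_*C',ee')$.
\end{definition}

Thus a morphism exhibits $L'$ as a slice of $L$, and $C$ records which part of the complement lies below the slice. The map $e\colon L'\sm\partial_-L'\to C$ is an open embedding, and $e_*$ preserves $\leq$ and $<$. Since $e$ and $e_*$ are injective, every morphism of $\cL$ is monic.

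Let $\cL_p$ be the category of cobordisms $L$ with a chain of cuts $A_0\leq\dots\leq A_p$, where morphisms must satisfy $e_*A_i'=A_i$. Let $\cL_p^\circ$ be the full subcategory on the objects with $A_0<\dots<A_p<L$. Then $\cL_\bullet$ is a simplicial category and $\cL^\circ_\bullet$ is a semisimplicial one. Remembering only the chain $A_0\subset\dots\subset A_p$ defines a simplicial functor $\cL_\bullet\to T_\bullet$.

\begin{lemma}\label{lem:cuts}
The maps $B\cL^\circ_\bullet\to B\cL_\bullet\to B\cL$ are equivalences.
\end{lemma}

\begin{proof}
The space $B\cL_\bullet$ is the homotopy colimit over $L\in\cL$ of the nerve of the poset of cuts of $L$. This poset has greatest element $L$. Similarly, $B\cL_\bullet^\circ$ is the homotopy colimit of the semisimplicial nerve of the relation $<$ on the cuts $A<L$. Given finitely many such cuts $A_j$, remove from $L$ a thin open collar of $\partial_+L$. The result is a cut $A$ with $A_j<A<L$ for all $j$. Appending $A$ to chains cones off the subcomplex on the $A_j$, so this nerve is contractible as well.
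\end{proof}

Next we show that these categories only see germs. This is a version of the passage from filtrations to subquotients in \cite[Section 1.3]{waldhausen}; compare also \cite{callesarazola}.

\begin{definition}
To an object of $T_p$, $\cL_p$ or $\cL_p^\circ$ we assign an \emph{ambient manifold} and a \emph{core} as follows.
\[\begin{array}{c|c|c}
\text{category}&\text{ambient manifold}&\text{core}\\ \hline
T_p&M_p&\overline{M_p\sm M_0}\rule{0pt}{13pt}\\
\cL_p&A_p&\overline{A_p\sm A_0}\cup w(A_0)\\
\cL_p^\circ&L&\overline{A_p\sm A_0}\cup w(A_0)
\end{array}\]
If $\cA$ is one of these categories, its \emph{germ groupoid} $\cG(\cA)$ has the same objects as $\cA$. A morphism is the germ along the core of a diffeomorphism over $X$ between neighborhoods of the cores in the ambient manifolds, which preserves the cores, the filtrations and the structures.
\end{definition}

A morphism of $\cA$ maps core onto core, and it is an open embedding of ambient manifolds near the core. We therefore have a functor $\gamma\colon\cA\to\cG(\cA)$.

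\begin{lemma}\label{lem:germ}
The map $B\cA\to B\cG(\cA)$ is an equivalence.
\end{lemma}

\begin{proof}
By Quillen's Theorem A it suffices to show that $\gamma/a$ is cofiltered for each object $a$. The core of $a$ has arbitrarily small neighborhoods $V$ of the following form. For $T_p$, add to the core a closed collar in $M_0$ of those components of $\partial M_0$ which lie in the interior of $M_p$. For $\cL_p$, add a closed collar of $w(A_0)$ in $A_0$; let $\partial_-V$ be the far end of this collar, and let $\partial_+V=w(A_p)$. For $\cL_p^\circ$, add also a closed collar of $w(A_p)$ outside $A_p$, and let $\partial_+V$ be its far end instead. In each case the induced filtration makes $V$ an object $a|_V$ of $\cA$, with a morphism to $a$.

Let $(b,\psi\colon b\to a)$ be an object of $\gamma/a$, and choose a representative of $\psi^{-1}$. For small $V$ it restricts to an $SK$-embedding $e$ of $V$, and $e$ underlies exactly one morphism $a|_V\to b$. Indeed, if $A^b_p$ is the last cut of $b$, then the cut $C$ must be $A_p^b$ in the case of $\cL_p$, and $A_p^b\cup e(V)$ in the case of $\cL_p^\circ$. Thus any two objects of $\gamma/a$ receive maps from a common $a|_V$. Two parallel morphisms of $\gamma/a$ have the same germ, so they agree on $a|_V$ when $V$ is small enough.
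\end{proof}

\begin{thm}\label{thm:boundary}
There is a fiber sequence of spectra, natural in $S$ and $X$,
\[K^\square(\Mfd^S(X))\xrightarrow{\ \partial\ }\Sp(\cL_0)\xrightarrow{\ \alpha\ }\Sp(\cL),\]
in which $\alpha$ forgets the cut.
\end{thm}

\begin{proof}
Consider the commutative square
\begin{equation}\label{eq:square}
\begin{tikzcd}\cL_0\ar[r]\ar[d]&\cL_p\ar[d]\\ T_0\ar[r]&T_p\end{tikzcd}
\end{equation}
whose horizontal maps are degeneracies. The category $T_0$ has an initial object, so $\Sp(T_0)\simeq0$.

For an object of $\cL_p$, each component of $w(A_0)$ either lies in the interior of $A_p$ or is a component of $w(A_p)$. In the first case it lies in $\overline{A_p\sm A_0}$. In the second case all of the $A_i$ coincide near it. Hence the core is the disjoint union
\[\overline{A_p\sm A_0}\ \sqcup\ \bigl(w(A_0)\cap w(A_p)\bigr),\]
and morphisms of $\cG(\cL_p)$ preserve this decomposition. Restricting germs to the two pieces gives a fully faithful functor
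\[\cG(\cL_p)\longrightarrow\cG(T_p)\times\cG(\cL_0).\]
It is essentially surjective. Indeed, an object $M_\bullet$ of $T_p$ comes from the cobordism $L=M_p$ with $\partial_-L=\partial M_p\cap M_0$, for which the second piece is empty. An object of $\cL_0$ comes from its degeneracy, for which the first piece is empty. A general pair comes from a disjoint union.

By Lemma~\ref{lem:germ}, the sequence
\[0\to\pi_*\Sp(\cL_0)\to\pi_*\Sp(\cL_p)\to\pi_*\Sp(T_p)\to0\]
is therefore exact, and $\Sp$ takes \eqref{eq:square} to a homotopy pushout. The square is natural in $[p]$. Realizing and applying Lemma~\ref{lem:cuts} gives a cofiber sequence $\Sp(\cL_0)\to\Sp(\cL)\to\Sp(T_\bullet)$, as desired.
\end{proof}

\begin{remark}\label{rem:boundary}
The class of a manifold $M$ in $K$-theory is given by the simplex $\emptyset\subset M$ of $T_\bullet$. This lifts, naturally in isomorphisms of $M$, to the simplex of $\cL_\bullet$ with $L=M$ and $\partial_-L=\emptyset$. Its two vertices have cores $\emptyset$ and $\partial M$. Thus $\partial$ takes the class of a manifold, or of a bundle of manifolds, to the class of its boundary. If $M$ is closed, its class comes from a loop in $B\cL$.
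\end{remark}

\section{Comparison with cobordism categories}

In this section we determine the topologized $K$-theory of a tangential structure $\theta$. Let $MT\theta$ be the Thom spectrum of $-\theta$. Over its own sphere bundle $\theta$ splits as $\R\oplus\theta'$, and there is a cofiber sequence
\[MT\theta\longrightarrow\Sigma^\infty_+B_\theta\longrightarrow MT\theta'\xrightarrow{\ \delta\ }\Sigma MT\theta;\]
see \cite[Proposition 3.1]{GMTW}. Let
\[\cM^\theta=\coprod_N\Bun(\R\oplus TN,\theta)\hq\Diff(N),\]
where $N$ runs over the diffeomorphism types of closed connected $(n-1)$-manifolds. The Pontryagin--Thom construction gives a map $\mu\colon\Sigma^\infty_+\cM^\theta\to MT\theta'$.

\begin{thm}\label{thm:top}
There is a fiber sequence
\[K^\square_\Delta(\theta)\xrightarrow{\ \partial\ }\Sigma^\infty_+\cM^\theta\xrightarrow{\ \delta\mu\ }\tau_{\geq0}\Sigma MT\theta.\]
Consequently there is a square
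\[\begin{tikzcd}K^\square_\Delta(\theta)\ar[r,"\chi"]\ar[d,"\partial"']&\Sigma^\infty_+B_\theta\ar[d]\\ \Sigma^\infty_+\cM^\theta\ar[r,"\mu"]&MT\theta'\end{tikzcd}\]
which exhibits $K^\square_\Delta(\theta)$ as the connective cover of the homotopy pullback.
\end{thm}

Let $\Cob^\theta$ be the nonunital topological category of $n$-dimensional $\theta$-cobordisms. We take cobordisms and their $\theta$-structures to be cylindrical near the ends, as in \cite{GRW10}. The main theorem of \cite{GMTW} states that the Pontryagin--Thom construction gives an equivalence
\[B\Cob^\theta\simeq\Omega^{\infty}\Sigma MT\theta.\]
On connected objects it restricts to $\delta\mu$. Labelling components by $I$ replaces $MT\theta$ by $MT\theta\wedge I_+$, and the construction commutes with relabelling and deletion. Hence $\Sp(\Cob^\theta)\simeq\tau_{\geq0}\Sigma MT\theta$; see also \cite{nguyen}.

\begin{lemma}\label{lem:cob}
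There is an equivalence of semisimplicial spaces $N_\bullet\Cob^\theta\simeq\Pi B\cL^{\circ}_\bullet$, where $S=\theta$. Moreover, $\Pi B\cL_0^\circ\to\Pi B\cL_0$ is an equivalence.
\end{lemma}

\begin{proof}
Let $\cA$ be $T_p$, $\cL_p$ or $\cL_p^\circ$. By Lemma~\ref{lem:germ} we may replace it by its germ groupoid. By isotopy extension, every filtered family over $\Delta^q_e$ is diffeomorphic to a constant one. Thus $\cG(\cA)$ is equivalent, simplicially in $q$, to a disjoint union of action groupoids. There is one for each diffeomorphism type of filtered core $W$. In it, the group of germs along $\Delta^q_e\times W$ of fiberwise filtered diffeomorphisms acts on the set of germs of $\theta$-structures.

A neighborhood of $W$ is obtained by attaching collars to $W$. By the parametrized uniqueness of collars, restriction to $W$ is an equivalence on the simplicial groups of diffeomorphisms. It is an equivalence on the simplicial sets of $\theta$-structures because the collars retract to $W$. We obtain
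\begin{equation}\label{eq:moduli}
\Pi B\cA\simeq\coprod_W\Bun(T|_W,\theta)\hq\Diff(W),
\end{equation}
where $T$ is the ambient tangent bundle and $\Diff(W)$ preserves the filtration. For both $\cL_0$ and $\cL_0^\circ$ the cores are the closed $(n-1)$-manifolds and $T|_W=\R\oplus TW$. This proves the second claim.

For $\cL_p^\circ$ the cores are the composites of $p$ cobordisms, and \eqref{eq:moduli} is the homotopy type of $N_p\Cob^\theta$ \cite[Sections 2 and 5]{GMTW}. The equivalence takes a smooth $q$-simplex of $N_p\Cob^\theta$ to the family of composite cobordisms, prolonged by cylinders at both ends. Since cobordisms are cylindrical near their ends, this commutes with the face maps up to identity germs.
\end{proof}

\begin{remark}\label{rem:MRS}
In \cite{MRS} the families are continuous and lie over compact simplices. The proof of \eqref{eq:moduli} for $T_p$ is the same in that setting, so restriction from $\Delta^q_e$ to $\Delta^q$ identifies our spectrum with theirs.
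\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Apply $\Pi$ to Theorem~\ref{thm:boundary}. By Lemmas~\ref{lem:cuts} and~\ref{lem:cob}, the map $\Pi B\cL_0\to\Pi B\cL$ is the inclusion of the space of objects into $B\Cob^\theta$. The space of objects is $\coprod_r(\cM^\theta)^r\hq\Sigma_r$, whose spectrum is $\Sigma^\infty_+\cM^\theta$ by the Barratt--Priddy--Quillen theorem \cite{segal74}. This gives the fiber sequence. The homotopy pullback in the statement is the fiber of $\delta\mu\colon\Sigma^\infty_+\cM^\theta\to\Sigma MT\theta$. Since $K^\square_\Delta(\theta)$ is connective, it is the connective cover of this fiber.
\end{proof}

\subsection*{Free boundaries}

The category $\Cobf^\theta$ of \cite{MRS} has the same objects as $\Cob^\theta$, but its morphisms may have extra, \emph{free}, boundary components. Attach a collar to the incoming end of a composite of cobordisms, and filter the result by its initial segments. Through the germ groupoids, this defines the comparison map $B\Cobf^\theta\to\Pi BT_\bullet$.

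\begin{thm}\label{thm:cobf}
For every tangential structure $\theta$, the map $\Omega B\Cobf^\theta\to K^\square_\Delta(\theta)$ is an equivalence of infinite loop spaces.
\end{thm}

\begin{proof}
Fix $X$. A \emph{marked cobordism} is a cobordism $L$ together with a union $D$ of components of $\partial_+L$. We define two categories of marked cobordisms. A morphism of $\widetilde\cL$ is a morphism $(C,e)$ of $\cL$ with $e^{-1}(D)=D'$. A morphism of $\cL^f$ is defined in the same way, except that the condition $e(\partial_+L')=w(C)$ is weakened to
\[e(\partial_+L'\sm D')=w(C)\sm D.\]
Thus $\widetilde\cL\subset\cL^f$. For $\widetilde\cL$ we define the relation $<$ and the cores exactly as before. For $\cL^f$ we use $w(A)\sm D$ in place of $w(A)$. In both cases germs must preserve markings. The proofs of Lemmas~\ref{lem:cuts} and~\ref{lem:germ} apply to both categories; for $\cL^f$ one takes collars of unmarked components only.

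The cores of $(\cL^f)^\circ_p$ are the composites of $p$ cobordisms with free boundary. The proof of Lemma~\ref{lem:cob} therefore gives $B\Cobf^\theta\simeq\Pi B\cL^f_\bullet$, and the comparison map is induced by the forgetful functor $\cL^f_\bullet\to T_\bullet$. Both $B\Cobf^\theta$ and $\Pi BT_\bullet$ are connected, so it suffices to show that $\Sp(\cL^f_\bullet)\to\Sp(T_\bullet)$ is an equivalence for each $X$.

Let $\widetilde\cZ\subset\widetilde\cL_0$ and $\cZ^f\subset\cL^f_0$ be the full subcategories on the objects with $w(A_0)\subset D$. Both are unions of components. Forgetting markings maps the square
\[\begin{tikzcd}\widetilde\cZ\ar[r]\ar[d]&\widetilde\cL_p\ar[d]\\ \cZ^f\ar[r]&\cL^f_p\end{tikzcd}\]
to the square \eqref{eq:square}. Objects of $\cZ^f$ have empty cores, so $B\cZ^f$ is contractible, as is $BT_0$. The core of an object of $\widetilde\cL_p$ is the disjoint union of its core in $\cL_p^f$ and of $A_0\cap D$. As in the proof of Theorem~\ref{thm:boundary}, this gives $\cG(\widetilde\cL_p)\simeq\cG(\cL_p^f)\times\cG(\widetilde\cZ)$. Hence $\Sp$ takes both squares to homotopy pushouts.

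The functor $\widetilde\cZ\to\cL_0$ induces an equivalence of germ groupoids. So does $\widetilde\cL^\circ_p\to\cL_p^\circ$, because the cores of these categories do not meet $\partial L$. By Lemmas~\ref{lem:cuts} and~\ref{lem:germ}, the maps $B\widetilde\cZ\to B\cL_0$ and $B\widetilde\cL_\bullet\to B\cL_\bullet$ are equivalences. After realization, our map of pushout squares is thus an equivalence on three corners. It is therefore an equivalence on the fourth.
\end{proof}

\section{\texorpdfstring{$K$}{K}-theory of manifolds with a local structure}

In this section we prove the main theorem. Fix a local structure $F$.

\begin{definition}
Let $\Gamma_F$ be the \'etale groupoid whose objects are the germs of sections of $F$ at points of $\R^n$, and whose morphisms are the germs of diffeomorphisms carrying one to another. The derivative $\Gamma_F\to GL_n(\R)$ defines an $n$-plane bundle $\nu$ on the classifying space $B\Gamma_F$. We write $MT\nu=(B\Gamma_F)^{-\nu}$.

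A \emph{boundary germ} is a closed $(n-1)$-manifold $N$ together with the germ along $N\times\{0\}$ of an $F$-structure on $N\times[-1,0]$. Isomorphisms are germs of structure-preserving diffeomorphisms of collars. We write $\Aut(N)$ for the discrete group of automorphisms.
\end{definition}

\begin{thm}\label{thm:main}
For every local structure $F$ there is a fiber sequence of spectra
\[K^\square(\Mfd^F)\xrightarrow{\ \partial\ }\bigvee_N\Sigma^\infty_+B\Aut(N)\xrightarrow{\ \alpha\ }\tau_{\geq0}\Sigma MT\nu,\]
where $N$ runs over the isomorphism classes of connected boundary germs.
\end{thm}

In view of Theorem~\ref{thm:boundary}, the task is to compute $B\cL^F$. Before doing so we introduce a structure which extends $F$ to families. An \emph{$F$-foliation} of a manifold $Y$ is a maximal atlas of submersions $f_a\colon Y_a\to\R^n$ and sections $s_a\in F(f_a(Y_a))$, such that near each point of $Y_a\cap Y_b$ we have $f_b=gf_a$ and $g^*s_b=s_a$ for a local diffeomorphism $g$. For a family $M$, let $\Phi(M)$ be the set of $F$-foliations of $\inte M$ which are transverse to the fibers. An $F$-structure on a manifold $L$ gives a horizontal $F$-foliation of $X\times\inte L$, and hence there is a functor $\cL^F\to\cL^\Phi(X)$.

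We will compare such categories one stalk at a time. The \emph{stalks} of a presheaf on $\Cart$ are the colimits of its values over the open balls around $0\in\R^k$, for $k\geq0$. The following fact is standard; see for example \cite{bunk}.

\begin{lemma}\label{lem:stalk}
A map of simplicial presheaves on $\Cart$ which is an equivalence on all stalks is an equivalence after applying $\Pi$.
\end{lemma}

\begin{proof}
For a space $Z$, the space $\Map(\Pi Y,Z)$ is the derived space of maps from $Y$ to the presheaf $X\mapsto\Map(X,Z)$. Indeed, both take homotopy colimits in $Y$ to homotopy limits, and they agree on representables. This presheaf satisfies hyperdescent \cite{DI}, so mapping into it inverts stalkwise equivalences \cite{DHI}.
\end{proof}

An object of a stalk of $\cL^S(-)$ is the germ of a family of cobordisms $L$. We write $L|_0$ for its central fiber. Since morphisms of $\cL$ are monic, the comma categories in the next two proofs are preorders.

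\begin{lemma}\label{lem:flat}
The map $B\cL^F\to\Pi B\cL^\Phi$ is an equivalence.
\end{lemma}

\begin{proof}
Regard $\cL^F$ as a constant presheaf. By Lemma~\ref{lem:stalk} and Quillen's Theorem A, it suffices to show that $Q=\cL^F/L$ is contractible for each germ $L$ of a foliated family. An object of $Q$ consists of $L'\in\cL^F$ and the germ of a morphism $(C,e)\colon X\times L'\to L$. Call it \emph{inner} if $e$ lands in $\inte L$.

The leaves define a flat connection on $\inte L$ which preserves the $F$-structures of the fibers. Any compact subset of $\inte L|_0$ can be transported along it, in a unique way, to all sufficiently close fibers. An inner object is therefore the same as a morphism of cobordisms $L'\to L|_0$ with image in the interior, where $L'$ has the induced $F$-structure. Any finite set of these factors through the complement of a thin open collar of $\partial L|_0$. So the inner objects form a directed preorder.

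Now let $y=(L',C,e)$ be any object of $Q$. The inner objects below $y$ are the morphisms into $L'$ whose image misses those boundary components which $e$ sends to $\partial L$. They form a directed preorder too, as one sees by removing thin collars of these components. By Theorem A the inclusion of the inner objects into $Q$ is an equivalence, and $Q$ is contractible.
\end{proof}

The $h$-principle that we want to apply is only available for open manifolds. The next lemma shows that this is enough.

\begin{lemma}\label{lem:open}
Let $S\to S'$ be a map of structures. Suppose that $\Pi S(-\times L)\to\Pi S'(-\times L)$ is an equivalence for every compact $n$-manifold $L$ without closed components. Then $\Pi B\cL^S\to\Pi B\cL^{S'}$ is an equivalence.
\end{lemma}

\begin{proof}
Let $\mathcal O^S(X)\subset\cL^S(X)$ be the full subcategory of families whose fibers have no closed components.

\smallskip\noindent
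\textbf{Closed components can be discarded:} We claim that $\Pi B\mathcal O^S\to\Pi B\cL^S$ is an equivalence for every $S$. As before, it suffices to show that $Q=\mathcal O^S/L$ is contractible for each germ $L$.

Let $Z$ be the space, with the supremum norm, of smooth functions on $L|_0$ which are negative on $\partial_-$, positive on $\partial_+$, and not identically zero on any closed component. It is the product of a nonempty convex set with one factor $C^\infty(W)\sm\{0\}$ for each closed component $W$. Since $n\geq1$, each $C^\infty(W)$ is infinite-dimensional. Thus $Z$ is weakly contractible.

For $y=(L',C,e)\in Q$, let $y_-$ and $y_+$ be the central fibers of
\[C\sm e(L'\sm\partial_-L')\qquad\text{and}\qquad(L\sm C)\cup w(C).\]
They are disjoint compact sets containing $\partial_-$ and $\partial_+$ respectively, and their complement is the interior of the slice. Let $Z_y$ be the set of smooth functions which are negative on $y_-$ and positive on $y_+$. It is open, convex and nonempty. It lies in $Z$, because the slice contains no closed component. If $y\leq y'$, then $y'_\pm\subset y_\pm$, and so $Z_y\subset Z_{y'}$.

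Fix $f\in Z$, and extend it to nearby fibers using a trivialization of $L$. For small regular values $\pm\epsilon$, the slice $f^{-1}[-\epsilon,\epsilon]$ has no closed components. Together with the cut $\{f\leq\epsilon\}$ it defines an object $y_\epsilon\in Q$, and $f\in Z_{y_\epsilon}$. If $f\in Z_y$, then by compactness $y_\epsilon\leq y$ for all small enough $\epsilon$. Thus $\{y\in Q\mid f\in Z_y\}$ is cofiltered.

The Seifert--van Kampen theorem of \cite[Theorem A.3.1]{lurie} states that a space is the homotopy colimit of a diagram of open subsets, provided that for each point the full subcategory of indices whose subset contains it is contractible. Hence $BQ\simeq\operatorname{hocolim}_{y}Z_y\simeq Z\simeq *$.

\smallskip\noindent
\textbf{Changing the structure:} The category $\mathcal O^S(X)$ is equivalent to its full subcategory on the product families. The $r$-simplices of the nerve of this subcategory are
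\[\coprod_{L_0,\dots,L_r}\Mor_X(L_0,L_1)\times\dots\times\Mor_X(L_{r-1},L_r)\times S(X\times L_r),\]
where $\Mor_X$ denotes morphisms of product families without structure. Since $\Pi$ commutes with coproducts, finite products and realization, $\Pi B\mathcal O^S\to\Pi B\mathcal O^{S'}$ is an equivalence.
\end{proof}

It remains to compare $\Phi$ with the tangential structure $\nu$. We use the following results. The first three are due to Haefliger \cite{haefliger70,haefliger71}, with $B\Gamma_F$ given by the join construction. The last is the theorem of Gromov \cite{gromov} and Phillips \cite{phillips}.
\begin{enumerate}
\item There is a principal $\Gamma_F$-bundle $E\Gamma_F\to B\Gamma_F$ such that every principal $\Gamma_F$-bundle $P$ over a manifold has a \emph{classifying map}, meaning a map of principal bundles $P\to E\Gamma_F$. Any two are homotopic through classifying maps of $P$.
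\item An $F$-foliation $\cF$ determines a principal bundle $P_\cF$ of germs of charts. A classifying map for $P_\cF$ induces a bundle map from the normal bundle of $\cF$ to $\nu$.
\item For every principal $\Gamma_F$-bundle $P$ over a manifold $Y$ there are a manifold $E$, an $F$-foliation $\cE$ of $E$, a continuous map $i\colon Y\to E$ and an isomorphism $P\cong i^*P_\cE$. On an open set where $P=P_\cF$, the map $i$ is smooth and transverse to $\cE$, and the isomorphism comes from $\cF=i^*\cE$.
\item If $U$ is an $n$-manifold without boundary and without compact components, the derivative is an equivalence from the space of smooth maps $U\to E$ transverse to $\cE$ to the space of bundle maps from $TU$ to the normal bundle of $\cE$.
\end{enumerate}
Let $\widetilde\Phi(M)$ be the set of pairs $(\cF,c)$, where $\cF\in\Phi(M)$ and $c$ is a classifying map for $P_\cF$. Let $\nu^\circ(M)$ be the set of bundle maps from the vertical tangent bundle of $\inte M$ to $\nu$. The normal bundle of $\cF$ is the vertical tangent bundle, so we have maps of structures
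\begin{equation}\label{eq:zigzag}
\Phi\longleftarrow\widetilde\Phi\longrightarrow\nu^\circ\longleftarrow\nu.
\end{equation}
For the last term we pull $\nu$ back to a CW approximation of $B\Gamma_F$. The following is Haefliger's classification of foliations on open manifolds, with parameters.

\begin{lemma}\label{lem:h}
The outer maps in \eqref{eq:zigzag} induce equivalences on $\Pi S(-\times L)$ for every compact $L$. The middle map does so if $L$ has no closed components.
\end{lemma}

\begin{proof}
Let $U=\inte L$. The claim about the right-hand map holds because $U\to L$ is a homotopy equivalence. The other presheaves extend to sheaves on all manifolds $X$, so we can use the criterion of \cite[Proposition 2.18]{MW}: a map of sheaves is an equivalence if each section of the target over $X$, with a lift given near a closed set $A\subset X$, is concordant relative to a neighborhood of $A$ to a section whose lift extends to $X$.

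For $\widetilde\Phi\to\Phi$ we must extend a classifying map given near $A$. By (1) there is a global classifying map, and near $A$ the two are homotopic. We interpolate between them using a cutoff function on $X$.

For $\widetilde\Phi\to\nu^\circ$, let $\ell\colon X\times TU\to\nu$ be a bundle map with a lift over a neighborhood $X_0$ of $A$. Let $P$ be the pullback of $E\Gamma_F$ to $X\times U$. Then $\ell$ amounts to a classifying map $c$ for $P$, together with an isomorphism $\phi$ from $X\times TU$ to the vector bundle associated to $P$. Over $X_0$ the pair $(P,\phi)$ comes from a foliation. Choose $(E,\cE,i)$ as in (3), a classifying map $c_E$ for $P_\cE$, and a closed neighborhood $A_1\subset X_0$ of $A$. As in the previous paragraph, we may deform $c$ relative to a neighborhood of $A$ until it equals $c_Ei$ outside a closed subset of $\inte A_1$. The lift over $X_0$ persists.

The pair $(i,\phi)$ is a family of bundle maps from $TU$ to the normal bundle of $\cE$, and over $X_0$ it is the fiberwise derivative of $i$. By (4) it is homotopic, relative to a neighborhood of $A_1$, to the derivative of a family $i'$ of transverse maps. We may take $i'$ to be smooth on $X\times U$. Composing this homotopy with $c_E$ outside $A_1$ deforms $\ell$ to the image of $(i'^*\cE,c')$, where $c'$ is $c$ over $A_1$ and $c_Ei'$ elsewhere.
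\end{proof}

We can now assemble the proof of the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The groupoid $\cG(\cL^F_0)$ is equivalent to the groupoid of boundary germs, which is freely generated under disjoint union by the connected ones. By Lemma~\ref{lem:germ} and the Barratt--Priddy--Quillen theorem, $\Sp(\cL_0^F)\simeq\bigvee_N\Sigma^\infty_+B\Aut(N)$. Lemmas~\ref{lem:flat}, \ref{lem:open} and~\ref{lem:h} give equivalences of $\Gamma$-spaces
\[B\cL^F\longrightarrow\Pi B\cL^\Phi\longleftarrow\Pi B\cL^{\widetilde\Phi}\longrightarrow\Pi B\cL^{\nu^\circ}\longleftarrow\Pi B\cL^{\nu}.\]
By Lemmas~\ref{lem:cuts} and~\ref{lem:cob} the last term is $B\Cob^\nu$. Thus $\Sp(\cL^F)\simeq\tau_{\geq0}\Sigma MT\nu$, and the result follows from Theorem~\ref{thm:boundary}.
\end{proof}

For computations we need to know the map $\alpha$. A map from a closed manifold $Y$ to $B\Aut(N)$ determines an $N$-bundle $E\to Y$, together with a collar of $E$ which carries a horizontal foliation tangent to $E$. Pushing $E$ into the interior of the collar gives a map $E\to B\Gamma_F$. We call $E$ a \emph{flat boundary bundle}. Write $SK^F_i$ for the kernel of $\partial$ on $K_i^\square(\Mfd^F)$.

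\begin{cor}\label{cor:rational}
If $\nu$ is oriented, then $SK_i^F\otimes\Q$ is the quotient of $H_{n+i}(B\Gamma_F;\Q)$ by the fundamental classes of the flat boundary bundles over closed stably framed $(i+1)$-manifolds.
\end{cor}

\begin{proof}
The outer maps in \eqref{eq:zigzag} are equivalences on all $L$. The last step in the proof of Lemma~\ref{lem:open} therefore shows that they induce equivalences on $\Pi B\cL_0$. By naturality of Theorem~\ref{thm:boundary}, the map $\alpha$ is the composite of $\delta\mu$ with the maps $B\Aut(N)\to\cM^\nu$ which give a flat boundary bundle the $\nu$-structure of its horizontal foliation. Now $SK_i^F$ is the cokernel of $\pi_{i+1}\alpha$, and the source of $\pi_{i+1}\alpha$ is a framed bordism group. The Hurewicz and Thom isomorphisms identify $\pi_iMT\nu\otimes\Q$ with $H_{n+i}(B\Gamma_F;\Q)$, and they take the Pontryagin--Thom class of $E\to Y$ to $[E]$.
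\end{proof}

\section{Computation of higher \texorpdfstring{$K$}{K}-groups}\label{sec:compute}

In this section we specialize to oriented manifolds, beginning with the topologized theory. Let $n\geq2$, let $\theta$ be the universal bundle over $BSO(n)$, and write $K^\Delta_i=\pi_iK^\square_\Delta(\theta)$. Then $MT\theta'=MTSO(n-1)$, and
\[\cM=\cM^\theta\simeq\coprod_NB\Diff^+(N),\]
where $N$ runs over the closed connected oriented $(n-1)$-manifolds. Let $SK_{n,i}$ be the kernel of $\partial$ on $K_i^\Delta$; for $i=0$ this is the classical group $SK_n$ \cite{HMMRS,MRS}. By Theorem~\ref{thm:top},
\begin{equation}\label{eq:coker}
SK_{n,i}\cong\operatorname{coker}\bigl(\pi^s_{i+1}(\cM_+)\to\pi_iMTSO(n)\bigr).
\end{equation}

By Remark~\ref{rem:boundary}, a bundle $E\to Y$ of closed oriented $n$-manifolds over a closed stably framed $i$-manifold has a class in $SK_{n,i}$, represented by its Pontryagin--Thom class. The map $\chi$ takes it to the parametrized Euler characteristic in $\pi_i^s(BSO(n)_+)$, that is, to the Becker--Gottlieb transfer followed by the classifying map of the vertical tangent bundle. The homomorphism
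\[\sigma\colon\pi_iMTSO(n)\longrightarrow\Omega^{SO}_{n+i}\longrightarrow\Z\]
given by the signature takes it to the signature of $E$.

\begin{thm}\label{thm:invariants}
Let $i\geq0$.
\begin{enumerate}
\item If $n$ is odd, the sequence
\[0\longrightarrow K_i^\Delta\xrightarrow{(\partial,\chi)}\pi_i^s(\cM_+)\oplus\pi_i^s(BSO(n)_+)\longrightarrow\pi_iMTSO(n-1)\]
is exact, and the last map is surjective for $i>0$.
\item If $n$ is even, then $SK_{n,i}$ is finitely generated and $\sigma$ descends to it. If $n\geq4$ and $4$ divides $n+i$, then $(\chi,\sigma)$ induces an isomorphism
\[SK_{n,i}\otimes\Q\cong H_i(BSO(n);\Q)\oplus\Q.\]
Otherwise $\chi$ induces an isomorphism $SK_{n,i}\otimes\Q\cong H_i(BSO(n);\Q)$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Write $n-1=2m$. By the Mayer--Vietoris sequence of the square in Theorem~\ref{thm:top}, it suffices to show that $\mu$ is surjective on $\pi_j$ for $j>0$. Let $\mathcal N$ be the moduli space of oriented $2m$-manifolds with boundary $S^{2m-1}$ whose Gauss map to $BSO(2m)$ is $m$-connected. It is nonempty, by surgery below the middle dimension. Form its mapping telescope under connected sum with $S^m\times S^m$. Galatius and Randal-Williams prove, for every $m\geq1$, that the Pontryagin--Thom map from this telescope to $\Omega^\infty MTSO(2m)$ is a homology isomorphism \cite[Theorem 1.5]{GRW17}. It is therefore an isomorphism on stable homotopy groups.

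A class $x\in\pi_jMTSO(2m)$ is the image under the counit of a reduced stable homotopy class of $\Omega^\infty MTSO(2m)$. Thus it comes from a reduced stable homotopy class of one stage $\mathcal N$ of the telescope. On that stage the map differs by a constant from the composite of $\mu$ with the map $\mathcal N\to\cM$ that glues in a disk. A constant does not affect reduced classes, so $x$ is in the image of $\mu$.

(2) Finite generation follows from \eqref{eq:coker}. By the same formula, the rational dual of $SK_{n,i}$ consists of those $c\in H^{n+i}(BSO(n);\Q)$ whose restriction $c'$ to $BSO(n-1)$ has vanishing fiber integral $\kappa_{c'}\in H^{i+1}(\cM;\Q)$. Ebert's theorem \cite[Theorem A]{ebert} states that, for fibers of odd dimension, a class $\kappa_{c'}$ of positive degree vanishes on $\cM$ exactly when $c'$ is a multiple of a component of the Hirzebruch $L$-class. The kernel of restriction to $BSO(n-1)$ is generated by the Euler class $e$. The dual of $SK_{n,i}\otimes\Q$ is thus spanned by $e\cdot H^i(BSO(n);\Q)$ and the component of $L$ in degree $n+i$.

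The map $MTSO(n)\to\Sigma^\infty_+BSO(n)$ induces multiplication by $e$, which is injective, and the $L$-class evaluates to $\sigma$. For $n=2$ every class of positive degree is divisible by $e$. For $n\geq4$ no component $L_k\in H^{4k}$ is divisible by $e$, because $L_k$ restricts nontrivially to $BSO(3)$. The result follows.
\end{proof}

We do not determine the finite kernel of $(\chi,\sigma)$ for even $n\geq4$. In low dimensions one can be more explicit.

\begin{example}
Let $n=2$. Then $\cM\simeq\CC P^\infty$, and the universal disk bundle gives a section of $\partial$. Therefore
\[K^\square_\Delta(\theta)\simeq\tau_{\geq0}MTSO(2)\vee\Sigma^\infty_+\CC P^\infty.\]
By \cite{MW}, the group $\pi_1MTSO(2)$ is the abelianization of the stable mapping class group, which is zero. Hence $K_1^\Delta\cong\Z/2$.
\end{example}

\begin{example}
Let $n=3$. The mapping class group of the closed surface of genus $g$ has abelianization $\Z/12$ for $g=1$ and $\Z/10$ for $g=2$, and it is perfect otherwise. Each component of $\cM$ contributes a further $\pi_1^s=\Z/2$, and so does $BSO(3)$. Since $\pi_1MTSO(2)=0$,
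\[K_1^\Delta\cong\Z/12\oplus\Z/10\oplus\bigoplus_{\mathbb N}\Z/2.\]
\end{example}

\subsection*{The discrete theories}

By \eqref{eq:moduli}, the oriented topologized theory is also $K^\square_\Delta$ of the structure of fiberwise orientations. It therefore receives a map from $K^\square(\Mfd^{\mathrm{or}})$. All of the structures in \eqref{eq:zigzag} map to fiberwise orientations, so this extends to a map from the fiber sequence of Theorem~\ref{thm:main} to that of Theorem~\ref{thm:top}.

\begin{prop}
Let $n\geq2$. The map $K_i^\square(\Mfd^{\mathrm{or}})\to K_i^\Delta$ is an isomorphism for $i\leq1$ and is surjective for $i=2$. The Godbillon--Vey number induces a surjection $SK^{\mathrm{or}}_{n+1}\otimes\Q\to\R$. In particular, the map is not injective for $i=n+1$.
\end{prop}

\begin{proof}
Thurston showed that $B\Gamma_{\mathrm{or}}\to BSO(n)$ is $(n+2)$-connected \cite{thurston}. Hence $\Sigma MT\nu\to\Sigma MTSO(n)$ is $3$-connected. For the first claim it now suffices to show that $B\Aut(N)\to B\Diff^+(N)$ is an isomorphism on $H_1$ and is surjective on $H_2$.

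By uniqueness of collars, the kernel of the surjection $\Aut(N)\to\pi_0\Diff^+(N)$ is a quotient of the identity component of $\Diff(N\times[-1,0])$. By Rybicki's theorem \cite{rybicki}, the identity component of the diffeomorphism group of a compact manifold with boundary of dimension at least $2$ is perfect. This proves the statement about $H_1$. Let $\Diff^+(N)^\delta$ be the underlying discrete group. The homotopy fiber of $B\Diff^+(N)^\delta\to B\Diff^+(N)$ is connected and has trivial $H_1$ \cite{thurston}, so this map is surjective on $H_2$. It factors through $B\Aut(N)$.

The Godbillon--Vey class gives a surjection $H_{2n+1}(B\Gamma_{\mathrm{or}};\Q)\to\R$, again by a theorem of Thurston; see \cite{mizutani}. By Corollary~\ref{cor:rational}, we must check that it vanishes on a flat boundary bundle $E$. The class is represented on the collar of $E$ by a form $\eta\wedge(d\eta)^n$, smooth up to the boundary, where $d\eta$ lies in the ideal generated by the conormal bundle of the foliation. Since the foliation is tangent to $E$, the image of its conormal bundle in $T^*E$ has rank $n-1$. Hence $(d\eta)^n$ restricts to zero on $E$. The last claim follows because $SK_{n,n+1}$ is finitely generated.
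\end{proof}

We end with a rigid structure. Bloch and Wigner identified $H_3(PSL_2(\CC);\Q)$, for the discrete group, with the rationalized Bloch group of $\CC$. See \cite{dupontsah} for this theorem and its relation to scissors congruence of hyperbolic polyhedra.

\begin{prop}
Let $F$ be the sheaf of oriented hyperbolic metrics on $3$-manifolds. Then
\[SK_0^F\otimes\Q\cong H_3(PSL_2(\CC);\Q).\]
\end{prop}

\begin{proof}
The groupoid $\Gamma_F$ is equivalent to the action groupoid of the discrete group $G=PSL_2(\CC)$ on $\mathbb H^3$, so $B\Gamma_F\simeq BG$. By Corollary~\ref{cor:rational}, we must show that the mapping torus of each $g\in\Aut(N)$ has trivial class in $H_3(G;\Q)$. This class is additive in $g$.

A hyperbolic collar is determined by the first and second fundamental forms of $N$. Thus $\Aut(N)$ is a closed subgroup of the compact Lie group of isometries of $N$, and it acts isometrically on a metric collar. After passing to a power we may assume that $g=\exp\xi$ for a Killing field $\xi$. If $\xi=0$ there is nothing to prove. Otherwise, since $g$ preserves $\xi$, the holonomy of the mapping torus fixes a nonzero element of $\mathfrak{sl}_2(\CC)$. It therefore lies in a subgroup $Z\subset G$ conjugate to the diagonal subgroup $\CC^\times$ or to the unipotent subgroup $\CC$. In both cases some element of $G$ conjugates $Z$ by inversion. This acts by $-1$ on $H_3(Z;\Q)=\Lambda^3(Z\otimes\Q)$, and trivially on $H_3(G;\Q)$. Hence $H_3(Z;\Q)\to H_3(G;\Q)$ is zero, as desired.
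\end{proof}

\end{document}
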